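# Five-dimensional division algebras over large finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the five-dimensional division algebras over $\mathbb F_q$ up to isotopy, for every prime power $q\ge149$. Besides the field and Albert's twisted fields there is exactly one further family. It has two parameters and can be described by a threefold version of BEL-configurations. Consequently there are exactly $2p^2-4p+1$ semifield planes of order $p^5$ for every prime $p\ge149$. We also classify the commutative division algebras of every prime dimension $n$ over $\mathbb F_q$ for $q>2n^4$.

## 1. Introduction

Let $K=\mathbb F_q$ and $F=\mathbb F_{q^n}$, with norm $N$ and trace $\operatorname{Tr}$, and let $k$ be an algebraic closure of $F$. A *division algebra* (presemifield) of dimension $n$ is a $K$-bilinear product $\circ$ on $F$ without zero divisors. We identify it with the trilinear form $T(x,y,z)=\operatorname{Tr}((x\circ y)z)$, and call such forms *nonsingular*. Nonsingularity is symmetric in the three variables [Kn].

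Two forms are *$K$-isotopic* if they differ by invertible $K$-linear substitutions in $x$, $y$ and $z$. Ordinary *isotopy* of products allows additive bijections. For prime $n$, Albert's *twisted fields* are the products $xy-cx^{q^i}y^{q^j}$, where $0,i,j$ are distinct modulo $n$ and $N(c)\ne0,1$.

### Previous results

Menichetti [M1] proved that every three-dimensional division algebra is isotopic to a field or a twisted field. In 1975 Kaplansky [Ka] conjectured the same in dimension five for large $q$. In 1996 Menichetti [M2] asserted it in every prime dimension.

In September 2026, Nagy and Zhou [NZ] found gaps in that proof and disproved the conjecture. For $q\equiv1\pmod3$ and $n\ge5$ coprime to $6$, they constructed $\varphi(n)$ further $K$-isotopy classes, which gives four in dimension five. This reopened Kaplansky's problem of determining the five-dimensional division algebras over large finite fields. We solve that problem.

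### New results

For a generator $\sigma$ of $\operatorname{Gal}(F/K)$ and $a,b\in F^*$, put

$$
W_{a,b}(x,y,z)=\det\begin{pmatrix}x&ax^\sigma&a^{1+\sigma}x^{\sigma^2}\\ y&by^\sigma&b^{1+\sigma}y^{\sigma^2}\\ z&z^\sigma&z^{\sigma^2}\end{pmatrix},
\qquad M(\sigma,a,b)=\operatorname{Tr}W_{a,b}.
$$

**Theorem A.** The form $M(\sigma,a,b)$ is nonsingular if and only if $N(a),N(b),1$ are distinct. For prime $n\ge5$, these division algebras form exactly $\frac{n-1}2(q-2)(q-3)$ classes under $K$-isotopy. None is isotopic to a field or a twisted field.

Thus such algebras exist for every $q\ge4$. The Nagy–Zhou algebras are the case $(a,b)=(\omega^2,\omega)$, with $\omega\in K$ of order three.

**Theorem B (main theorem).** Let $q\ge149$. Every five-dimensional division algebra over $K$ is $K$-isotopic to exactly one of the following.

1. The field $F$.
2. A twisted field $xy-cx^{q^i}y^{q^j}$ with $i\in\{1,2\}$ and $j\in\{1,2,3,4\}\setminus\{i\}$. One $c$ is taken for each value of $N(c)$ in $K\setminus\{0,1\}$.
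3. An algebra $M(\sigma,a,b)$ with $x^\sigma=x^q$ or $x^{q^2}$. One pair $(a,b)$ is taken for each ordered pair $(N(a),N(b))$ of distinct elements of $K\setminus\{0,1\}$.

Hence there are $2q^2-4q+1$ classes under $K$-isotopy. If $q=p^h$, the number of isotopy classes is
$$\frac1h\sum_{d\mid h}\varphi(h/d)\,(2p^{2d}-4p^d+1).$$

By Albert's theorem [Al], isotopy classes correspond to isomorphism classes of semifield planes. This gives the count in the abstract.

We also prove Menichetti's assertion for commutative algebras in all prime dimensions.

**Theorem C.** Let $n$ be prime and $q>2n^4$. Every commutative division algebra of dimension $n$ over $K$ has the form $x\circ y=L(L'x*L'y)$, with $L,L'$ invertible and $K$-linear. Here either $x*y=xy$, or $q$ is odd and $x*y=xy^\sigma+x^\sigma y$ for a generator $\sigma$.

We do not classify noncommutative algebras of prime dimension $n\ge7$, and we do not claim that $149$ is optimal. Some bound is needed, since there are proper semifields of order $32$ [Kn].

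### Method and related work

Lavrauw and Sheekey [LS, §5.2] observe that the defining condition of a BEL-configuration [BEL] in $F^2$ is the nonvanishing of a $2\times2$ determinant, and that this determinant is itself a semifield product. Our construction has a similar form, with three subspaces of $F^3$. The resulting family is a difference analogue of Grozman's bilinear operator [Gr], which comes from the Wronskian of three functions.

For the classification, we show that a five-dimensional algebra which is not a field or a twisted field must contain such a $3\times3$ determinant. The initial reduction to norm forms is Menichetti's idea, and we reprove it. Ranks at the vertices of a norm form were used as isotopy invariants in [NZ]. No result of [M2] is used.

## 2. Threefold BEL-configurations

Call $K$-subspaces $U_1,\dots,U_r\subset F^r$, each of dimension $n$, an *$r$-fold BEL-configuration* if $\det(u_1,\dots,u_r)\ne0$ for all nonzero $u_i\in U_i$.

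For $r=2$ this is the notion in [LS]. Twisted fields arise from $U_1=\{(x,cx^{q^i})\}$ and $U_2=\{(y^{q^j},y)\}$.

For $r=3$, fix nonzero $u_1,u_2$. The map $u_3\mapsto\det(u_1,u_2,u_3)$ from $U_3$ to $F$ is injective, hence bijective. Therefore $\operatorname{Tr}\det(u_1,u_2,u_3)$ is nonsingular.

**Lemma 1.** If $N(a),N(b),1$ are distinct, the three rows of $W_{a,b}$ range over a threefold BEL-configuration. Otherwise $M(\sigma,a,b)$ is singular.

*Proof.* Extend $\sigma$ to $k$ as $x\mapsto x^{q^s}$ with $s\ge1$. Choose $\xi,\eta\in k^*$ with $\xi^\sigma=a\xi$ and $\eta^\sigma=b\eta$. Then $\xi\eta W_{a,b}(x,y,z)$ is the Moore determinant of $\xi x,\eta y,z$. It is nonzero exactly when these elements are independent over $\mathbb F_{q^s}$. For $x,y,z\in F^*$ they are eigenvectors of the $\mathbb F_{q^s}$-linear map $\sigma^n$, with eigenvalues $N(a),N(b),1$. This proves the first assertion.

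If $N(a)=N(b)$, Hilbert's Theorem 90 gives $x,y\ne0$ with $ax^\sigma/x=by^\sigma/y$. The first two rows are then proportional. The other two cases are the same. ∎

**Lemma 2.** If $3\nmid n$ and $\gamma\in F^*$, then $\operatorname{Tr}(\gamma W_{a,b})$ is $K$-isotopic to $M(\sigma,a,b)$.

*Proof.* We have $W_{a,b}(gx,gy,gz)=g^{1+\sigma+\sigma^2}W_{a,b}(x,y,z)$. Choose $m>0$ with $3m\equiv1\pmod n$, and take $g=\gamma^{1+\sigma^3+\dots+\sigma^{3(m-1)}}$. Then $g^{1+\sigma+\sigma^2}\in\gamma K^*$. ∎

## 3. Normal forms in prime dimension

From now on $n$ is prime. Fix a generator $\sigma$ and write $x_i=x^{\sigma^i}$. Every $K$-trilinear form on $F$ is uniquely
$$T=\sum_{i,j,l\in\mathbb Z/n}T_{ijl}\,x_iy_jz_l,\qquad T_{ijl}\in F,\quad T_{i+1,j+1,l+1}=T_{ijl}^\sigma .$$
We extend scalars to $k$, so that the $x_i,y_j,z_l$ become independent coordinates on three spaces $X,Y,Z\cong k^n$. In each space the standard basis is denoted by $(e_i)$.

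The *support* $S=\{(i,j,l):T_{ijl}\ne0\}$ is a union of *orbits* under translation by $(1,1,1)$. We use three elementary facts.

- Applying $\sigma$ to coordinates and increasing all indices by one takes $T$ to $T^\sigma$. So statements about ranks and vanishing remain true when all indices are translated together.
- Substituting $y^{\sigma^t}$ for $y$ is a $K$-isotopy that shifts the $y$-indices alone. The same holds for $x$ and $z$.
- Changing $\sigma$ multiplies all indices by a unit.

Call a nonsingular $T$ *normal* if the determinants of the bilinear forms $T(x,\cdot,\cdot)$, $T(\cdot,y,\cdot)$ and $T(\cdot,\cdot,z)$ are nonzero multiples of $\prod x_i$, $\prod y_i$ and $\prod z_i$ respectively.

**Lemma 3.** Suppose that $q>2n^4$, or that $n=5$ and $q\ge149$. Then every nonsingular $T$ is $K$-isotopic to a normal form.

*Proof.* In $K$-bases, $f(x)=\det T(x,\cdot,\cdot)$ is a form of degree $n$ in $n$ variables with no nontrivial $K$-zero. By the Chevalley–Warning theorem it is irreducible over $K$. As $n$ is prime, $f$ is either absolutely irreducible or a scalar times a product of $n$ conjugate linear forms over $F$.

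In the second case, the common kernel of these forms is defined over $K$, so it is zero. One of the forms then identifies the $x$-space with $F$ so that $f$ is a multiple of $\prod x_i$. The same applies to $y$ and $z$. It remains to exclude absolute irreducibility.

If $q>2n^4$, an absolutely irreducible affine $K$-hypersurface of degree $n$ has a $K$-point [CM]. Apply this to an affine chart of $f=0$.

Now let $n=5$ and $q\ge149$. An absolutely irreducible projective plane $K$-curve of degree at most $5$ has at least $q+1-12\sqrt q>0$ rational points [AP]. The restriction of $f$ to a $K$-plane of $\mathbb P^4$ has no rational points. By Chevalley–Warning it has no $K$-factor of degree at most $2$, so it is irreducible over $K$. It therefore consists of five conjugate lines.

Fix a $K$-line $\Lambda$. It meets $f=0$ in five distinct conjugate points. Let $P$ be one of them. Then $P$ is a smooth point, and its tangent hyperplane $\Pi$ does not contain $\Lambda$. For every $K$-plane $E\supset\Lambda$, the line of the plane section through $P$ lies in $\Pi$, so it equals $E\cap\Pi$.

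Use coordinates $(t,u)$ on $\Pi$, where $u=(u_1,u_2,u_3)$ are $K$-linear equations of $\Lambda$. Write $f|_\Pi=\sum_j t^{5-j}f_j(u)$. We have shown that each $f_j$ vanishes on $K^3\setminus\{0\}$. Since $f_j$ is homogeneous of degree $j<q$, it is zero. So $f$ has a linear factor. ∎

The next two lemmas hold for every permutation of $X,Y,Z$.

**Lemma 4.** Let $T$ be normal. The corank of $T(x,\cdot,\cdot)$ is at most the number of zero coordinates of $x$. Consequently, if an irreducible variety $V\subset X$ of codimension $m$ has generic corank at least $m$, then $V$ is a coordinate subspace and its generic corank is exactly $m$.

*Proof.* The determinant vanishes at $x$ to order at least the corank. The order of vanishing of $\prod x_i$ is the number of zero coordinates. At most $m$ coordinates can vanish identically on $V$, and if $m$ do, they define $V$. ∎

**Lemma 5.** Let $T$ be normal. Suppose $T(A,B,C)=0$ for nonzero subspaces $A\subset X$, $B\subset Y$, $C\subset Z$ whose codimensions sum to $n$. Then $S$ has at most two orbits.

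*Proof.* For $x\in A$ the corank is at least $\dim B+\dim C-n=\operatorname{codim}A$. By Lemma 4, $A$ is a coordinate subspace, and so are $B$ and $C$. Let $I,J,L\subsetneq\mathbb Z/n$ index the coordinates that vanish on them.

Let $(i,j,l)\in S$. All translates of this triple lie in $S$, so $I-i$, $J-j$ and $L-l$ cover $\mathbb Z/n$. Their sizes sum to $n$, so they partition it. Let $\zeta\in\mathbb C$ be a primitive $n$th root of unity, and let $u,v,w$ be the sums of $\zeta^t$ over $I,J,L$. Then
$$u\zeta^{-i}+v\zeta^{-j}+w\zeta^{-l}=0.$$
Since $n$ is prime, each of $u,v,w$ vanishes only if its index set is empty. At most one of the three sets is empty.

Suppose $uvw\neq0$, and translate so that $i=0$. Then $v\zeta^{-j}$ lies on two fixed circles with distinct centres $0$ and $-u$. So there are at most two possibilities for $j$, and $j$ determines $l$.

Otherwise, say $u=0$. Then $l-j$ is a constant $d$, and $T=\sum_j\lambda_j(x)y_jz_{j+d}$ with linear forms $\lambda_j$. By normality each $\lambda_j$ is a monomial, so there is one orbit. ∎

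A nonsingular form with at most two orbits is $K$-isotopic to some $xy-cx^{q^i}y^{q^j}$. If $c=0$, or if two of $0,i,j$ coincide, this is $K$-isotopic to the field. Otherwise Hilbert's Theorem 90 forces $N(c)\ne1$, and it is a twisted field.

The next lemma describes $T$ along a coordinate hyperplane. Put $H=\{x\in X:x_0=0\}$, and write $x\circ y=T(x,y,\cdot)\in Z^*$. A generic $x\in H$ has corank one. Choose a nonzero polynomial map $v:H\to Y$ with $x\circ v(x)=0$, for example a column of the adjugate matrix.

**Lemma 6.** Let $T$ be normal.

(a) The closure $B$ of $\{\lambda v(x):\lambda\in k,\ x\in H\}$ is a proper coordinate subspace of $Y$. For generic $x\in H$ we have $x\circ B=H\circ v(x)$.

(b) There is a nonzero coordinate subspace $C\subset Z$ such that the maximal rank of $T(\cdot,\cdot,z)|_{H\times B}$ for $z\in C$ is
$$r=\dim B+\dim C-n-1,$$
and $r$ is even.

*Proof.* (a) Put $d=\dim B$. The closure of $\{(x,\lambda v(x))\}$ is irreducible of dimension $n$. Its fibre over a generic $y\in B$ has dimension $n-d$ and lies in the kernel of $x\mapsto x\circ y$. By Lemma 4, $B$ is a coordinate subspace and this kernel has dimension exactly $n-d$. The kernel thus equals the fibre, so it lies in $H$. It is nonzero, so $d<n$.

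Take $x\in H$ generic and $y=v(x)$. Then $H\circ y$ and $x\circ B$ both have dimension $d-1$. Let $\theta:H\to B$ be the differential of $v$ at $x$. For $x'\in H$, the coefficients of $t$ and $t^2$ in $(x+tx')\circ v(x+tx')=0$ give
$$x'\circ y=-x\circ\theta(x'),\qquad x'\circ\theta(x')\in x\circ B.\tag{1}$$
The first identity gives $H\circ y\subset x\circ B$, so the two spaces are equal. Since the kernel of multiplication by $x$ is $ky$, it also gives $\theta(H)+ky=B$.

(b) Choose a dense open $B^0\subset B$ consisting of nonzero multiples of vectors $v(x)$, with $x$ generic as above. The variety
$$\Sigma=\{(y,z)\in B^0\times Z:\ T(H,y,z)=0\}$$
is a vector bundle of rank $n-d+1$ over $B^0$. So it is irreducible of dimension $n+1$. Let $C$ be the closure of its image in $Z$.

For generic $z\in C$, the fibre of $\Sigma$ is a nonempty open subset of the linear space $\{y\in B:T(H,y,z)=0\}$. That space therefore has dimension $n+1-\dim C$, which gives the formula for $r$. Imposing the single further condition $T(e_0,y,z)=0$ shows that $T(\cdot,\cdot,z)$ has corank at least $n-\dim C$. By Lemma 4, $C$ is a coordinate subspace.

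Finally, take $(y,z)\in\Sigma$ with $z$ generic, and the corresponding $x$ and $\theta$. Then $z$ annihilates $H\circ y=x\circ B$. By (1), the form $(x',x'')\mapsto T(x',\theta(x''),z)$ on $H$ is alternating. Its rank is $r$, because $\theta(H)+ky=B$ and $T(H,y,z)=0$. Hence $r$ is even. ∎

### Proof of Theorem C

In Lemma 3, use the same substitution for $x$ and $y$. Then $T$ is normal and symmetric in $x,y$.

Apply Lemma 6(a) with $Y$ and $Z$ interchanged. We obtain $v:H\to Z$ with $T(x,\cdot,v(x))=0$, and a subspace $B=\langle e_l:l\in J\rangle$ with $T(x,\cdot,B)=T(H,\cdot,v(x))$ for generic $x\in H$. Evaluate these linear forms at $x$. By symmetry,
$$T(x,x,B)=T(H,x,v(x))=T(x,H,v(x))=0.$$
So $x_0$ divides $T(x,x,e_l)$ for all $l\in J$. By translation, $x_{-l}$ divides $Q(x)=T(x,x,e_0)$ for all $l\in J$. The quadratic form $Q$ represents squaring in the algebra, so $Q\neq0$. Hence $|J|\le2$.

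If $J=\{l\}$, then $T(H,Y,e_l)=0$. By symmetry $T(x,y,e_l)=cx_0y_0$, which is the field case.

If $|J|=2$, then $Q=cx_ix_j$ with $i\ne j$. In characteristic two the diagonal of a symmetric bilinear form has no mixed terms, so $q$ is odd. The product is then $\frac c2(x_iy_j+x_jy_i)$. ∎

## 4. Isotopy classes and the proof of Theorem A

Let $n\ge5$ be prime. The field is normal. So are the twisted fields, whose three determinants are $\pm(1-N(c))$ times the product of the coordinates.

A nonsingular $M(\sigma,a,b)$ is also normal. Restrict it to $x_0=y_0=z_0=0$, and use the coordinates $a^{\sigma+\dots+\sigma^{i-1}}x_i$, $b^{\sigma+\dots+\sigma^{i-1}}y_i$ and $z_i$ for $1\le i<n$. The restriction becomes an alternating trilinear form on a space of even dimension $n-1$. Its contraction with a nonzero vector is alternating and degenerate, so has rank at most $n-3$. Restoring one row and one column gives rank at most $n-1$. Thus $x_0$ divides $\det T(x,\cdot,\cdot)$, and by translation so does every $x_i$. The same holds for $y$ and $z$.

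A $K$-isotopy between normal forms permutes the linear factors of each determinant. It therefore has the shape
$$(x,y,z)\mapsto(g_1x^{\sigma^{s_1}},\,g_2y^{\sigma^{s_2}},\,g_3z^{\sigma^{s_3}}).$$
It translates the support by $(s_1,s_2,s_3)$, so it preserves the number of orbits. That number is $1$ for the field, $2$ for twisted fields and $6$ for $M(\sigma,a,b)$.

**Twisted fields** (compare [BJJ]). The difference of the two orbits determines $(i,j)$ up to sign. Exchanging the two terms replaces $(i,j,N(c))$ by $(-i,-j,N(c)^{-1})$. For fixed $(i,j)$ the three shifts must agree. A common shift conjugates $c$, and scaling multiplies $c$ by an arbitrary element of norm one. So $N(c)$ is a complete invariant.

**The algebras $M(\sigma,a,b)$.** The differences $i-j$ and $j-l$ each sum to zero over the six orbits. Hence $6(s_1-s_2)\equiv6(s_2-s_3)\equiv0$, the shifts agree, and the support is preserved. A three-term progression in $\mathbb Z/n$ determines its difference up to sign, so $\sigma$ is determined up to inversion. Reversing the columns of $W_{a,b}$ replaces $(\sigma,N(a),N(b))$ by $(\sigma^{-1},N(a)^{-1},N(b)^{-1})$.

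For fixed $\sigma$ we have $a=-T_{120}/T_{021}$ and $b=-T_{210}/T_{201}$. A common shift conjugates these, and scaling replaces them by
$$a(g_1/g_3)^{\sigma-1},\qquad b(g_2/g_3)^{\sigma-1}.\tag{2}$$
So $N(a)$ and $N(b)$ are invariants. They are complete invariants by Hilbert's Theorem 90, Lemma 2 and the identity
$$W_{a,b}(gx,hy,z)=gh\,W_{ag^{\sigma-1},\,bh^{\sigma-1}}(x,y,z).$$
With Lemma 1, this gives $\frac{n-1}2(q-2)(q-3)$ classes.

Finally, the three maps in any isotopy between $K$-bilinear presemifields are $K$-semilinear with a common companion automorphism ([MP, Theorem 2.2]; see also [NZ, §2.2]). So isotopy classes are the orbits of $\operatorname{Aut}K$ on $K$-isotopy classes, and $\operatorname{Aut}K$ acts through the norms above. This proves Theorem A. ∎

## 5. Dimension five

We need the classification of matrix spaces of rank two [At, EH]. We include a proof valid in all characteristics.

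**Lemma 7.** Let $\mathcal M$ be a linear space of bilinear forms on $V\times V'$ over $k$, of maximal rank two. Then one of the following holds.

(i) $\mathcal M$ vanishes on a product of two subspaces whose codimensions sum to two.

(ii) There are surjections $\pi:V\to k^3$ and $\pi':V'\to k^3$ with $\mathcal M=\{\det(\pi\,\cdot,\pi'\cdot,u):u\in k^3\}$.

*Proof.* Choose bases in which $\mathcal M$ contains $\left(\begin{smallmatrix}I_2&0\\0&0\end{smallmatrix}\right)$, and write its general element as $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$. The identity $D=C(A+tI)^{-1}B$ gives $D=0$ and $CB=CAB=0$. If $B=0$ or $C=0$, then (i) holds.

Otherwise $B$ and $C$ have generic rank one, and the line $\operatorname{im}B=\ker C$ is $A$-invariant. If this line is constant, then (i) holds.

Suppose it is not constant. A rank-one matrix of linear forms has constant image or constant kernel. So after constant changes of basis, $B$ has a single nonzero column $\beta=(\beta_1,\beta_2)^{\mathsf T}$ and $C$ has a single nonzero row $(\beta_2,-\beta_1)$, where $\beta_1,\beta_2$ are independent linear forms. Then $A\beta=s\beta$ for a linear form $s$. The rows of $A-sI$ are constant multiples of $(\beta_2,-\beta_1)$, so row operations make $A=sI$. The element $\left(\begin{smallmatrix}I_2&0\\0&0\end{smallmatrix}\right)$ shows that $s$ is independent of $\beta_1,\beta_2$. Up to the order and signs of rows, what remains is the general alternating $3\times3$ matrix. This is (ii). ∎

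**Proposition 8.** Let $n=5$, and let $T$ be normal with more than two orbits. Then $T$ is $K$-isotopic to some $M(\sigma,a,b)$.

*Proof.* **Step 1: a $3\times3$ determinant.** Take $B,C,r$ from Lemma 6. If $r=0$, then Lemma 5 applies to $H,B,C$, contrary to the hypothesis. Since $r$ is even and $r\le4+5-6$, we get $r=2$ and
$$(\dim B,\dim C)=(3,5)\ \text{ or }\ (4,4).$$
Apply Lemma 7 to the forms $T(\cdot,\cdot,z)|_{H\times B}$ with $z\in C$. In case (i), $T$ vanishes on a product of three nonzero subspaces of total codimension $5$, which again contradicts Lemma 5. Hence
$$T(x,y,z)=\det(\pi_1x,\pi_2y,\pi_3z)\quad\text{on }H\times B\times C,\tag{3}$$
where $\pi_1,\pi_2,\pi_3$ are surjections onto $k^3$.

**Step 2: the case $(3,5)$ is impossible.** Here $v_0=\pi_2^{-1}\pi_1:H\to B$ is a linear surjection with $x\circ v_0(x)=0$. Every three-element subset of $\mathbb Z/5$ is an arithmetic progression. After changing $\sigma$ and shifting $y$, we may assume $B=\langle e_{-1},e_0,e_1\rangle$. Let $v_t:H_t\to B_t$ be the translates of $v_0$, where $H_t=\{x_t=0\}$. Let $v_{t,j}$ be the $j$th coordinate of $v_t$.

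Suppose the corank is at least two on $H_0\cap H_t$ for all $t\ne0$. Then on $H_0$ every $4\times4$ minor of $T(x,\cdot,\cdot)$ is a constant multiple of $x_1x_2x_3x_4$. The generic kernel on $H_0$ is then constant, which is false.

So for some $t\neq0$ the generic corank on $H_0\cap H_t$ is one. On this space $v_0$ and $v_t$ are pointwise proportional linear maps, each of rank at least two. They therefore differ by a nonzero constant factor. Their image lies in $B_0\cap B_t$, so $t=\pm1$. By translation, the proportionality holds for both signs.

It follows that $v_{0,-1}$ vanishes on $H_0\cap H_1$, so it is a nonzero multiple of $x_1$. Likewise $v_{0,1}$ is a nonzero multiple of $x_{-1}$. By translation, $v_{1,0}$ and $v_{-1,0}$ are nonzero multiples of $x_2$ and $x_{-2}$. Hence $v_{0,0}$ is a nonzero multiple of $x_2$ on $H_0\cap H_1$, and a multiple of $x_{-2}$ on $H_0\cap H_{-1}$. The vector $e_2$ lies in both spaces, and evaluating there gives a contradiction.

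So we are in the case $(4,4)$. After shifting $y$ and $z$, we have $B=\{y_0=0\}$ and $C=\{z_0=0\}$. The situation is now symmetric in the three variables.

**Step 3: a common frame.** Let $\nu_m$ span $\ker\pi_m$. Since $T(\nu_1,B,C)=0$, the form $T(\nu_1,\cdot,\cdot)$ has rank at most two. By Lemma 4, $\nu_1$ has at most two nonzero coordinates. Thus either one of $\pi_1e_1,\dots,\pi_1e_4$ is zero, or two of them are nonzero and proportional. In both cases they determine three independent lines of $k^3$. The same holds for $\pi_2$ and $\pi_3$.

*We claim that the three lines are the same for $\pi_1$, $\pi_2$ and $\pi_3$.*

Choose linear sections of the $\pi_m$, and so identify $H,B,C$ with $k^3\oplus k\nu_m$ for $m=1,2,3$. For $0\ne p\in k^3$, let $\ell_m$ be the plane with ordered basis $(p,\nu_m)$. Define three $2\times2$ matrices, with entries polynomial in $p$:

- $P$ is the matrix of $T(e_0,\cdot,\cdot)$ on $\ell_2\times\ell_3$;
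- $Q$ is the matrix of $T(\cdot,e_0,\cdot)$ on $\ell_3\times\ell_1$;
- $R$ is the matrix of $T(\cdot,\cdot,e_0)$ on $\ell_1\times\ell_2$.

Put $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and choose $w,w'\in k^3$ with $\det(p,w,w')=1$. Let $x=sp+t\nu_1$ and $\xi=(s,t)^{\mathsf T}$. Use the bases $(e_0;\,p,\nu_2;\,w,w')$ of $Y$ and $(e_0;\,p,\nu_3;\,w,w')$ of $Z$, whose determinants do not depend on $p$. By (3), the form $T(x,\cdot,\cdot)$ has block matrix
$$\begin{pmatrix}*&(Q\xi)^{\mathsf T}&*\\ R^{\mathsf T}\xi&0&0\\ *&0&sJ\end{pmatrix}.$$
Consider the coefficient of $\varepsilon$ in $\det T(x+\varepsilon e_0,\cdot,\cdot)$. Because of the zero blocks, every contributing term takes its factor $\varepsilon$ from the central block $\varepsilon P$. The coefficient is therefore $-s^2(Q\xi)^{\mathsf T}\operatorname{adj}(P)R^{\mathsf T}\xi$. Using $\operatorname{adj}P=JP^{\mathsf T}J^{\mathsf T}$ and normality, we get
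$$s^2\,\xi^{\mathsf T}RJPJQ\,\xi=\kappa\,x_1x_2x_3x_4\tag{4}$$
for a constant $\kappa\neq0$.

In any characteristic, a binary form $\xi^{\mathsf T}G\xi$ has discriminant $\operatorname{tr}(GJ)^2-4\det(GJ)$. So the binary form in (4) has discriminant
$$\Delta(p)=\operatorname{tr}(RJ\,PJ\,QJ)^2-4\det(RJ\,PJ\,QJ).$$
This is unchanged when $P,Q,R$ are permuted cyclically. Hence the same calculation for $y$ or for $z$ gives the same polynomial $\Delta$.

Now compute $\Delta$ from the right side of (4). Let $\lambda_1,\lambda_2,\lambda_3$ be the coordinates of $p$ in a basis along the three lines of $\pi_1$. Up to renumbering and rescaling the $x_i$, there are two cases.

- If $\nu_1=e_4$, the binary form is a constant times $\lambda_1\lambda_2\lambda_3\,s(s\mu+t)$, with $\mu$ linear in $p$.
- If $\nu_1=e_3-e_4$, it is a constant times $\lambda_1\lambda_2(s\mu+t)(s\mu'-t)$, with $\mu+\mu'=\lambda_3$.

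In both cases $\Delta$ is a nonzero constant times $(\lambda_1\lambda_2\lambda_3)^2$. By unique factorisation, $\Delta$ determines the three lines. This proves the claim.

**Step 4: the support.** Call the three lines *colours* $1,2,3$. Give an index $i\in\{1,2,3,4\}$ the $X$-colour of $\pi_1e_i$, and leave it uncoloured if $\pi_1e_i=0$. Define $Y$-colours and $Z$-colours similarly. Each colouring uses all three colours. It has either one uncoloured index or one colour class of size two. By (3), for nonzero $i,j,l$,
$$(i,j,l)\in S\iff i,j,l\text{ have three different colours},\tag{5}$$
where $i,j,l$ are coloured in $X,Y,Z$ respectively.

Suppose the $Z$-colouring has a class $D$ of size two, say of colour $3$. Write $\{1,2,3,4\}\setminus D=\{u,u'\}$. We show:

(∗) *After possibly exchanging $u$ and $u'$, the classes of colours $1$ and $2$ are $\{u\}$ and $\{u'\}$ in both $X$ and $Y$.*

Let the $X$-colour of $i$ and the $Y$-colour of $j$ be $1$ and $2$, in either order. Put $E=\{l:(i,j,l)\in S\}$, so that $E\supset D$. By translating (5), for each $t\notin\{i,j\}$ the set $E\setminus\{t\}$ either has at most one element or equals $D+t$.

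If $|E|\ge3$, then $E$ must consist of exactly three such values $t$, and all three pairs in $E$ are translates of $D$. This is impossible, because the translates of $D$ are the edges of a pentagon. So $E=D$. Every $t\notin D\cup\{i,j\}$ now satisfies $D+t=D$, that is, $t=0$. Hence $\{i,j\}=\{u,u'\}$. This holds for all such $i,j$ and both orders of the colours, which proves (∗). The statement also holds with $X,Y,Z$ permuted.

Next suppose some index $m$ is uncoloured, say in $X$. Translating (5) shows that
$$\text{every }(i,j,l)\in S\text{ satisfies }j=i-m\text{ or }l=i-m.\tag{6}$$
If $Z$ has a class $D$ of size two, then by (∗) both $(u,u',l)$ and $(u',u,l)$ lie in $S$ for both $l\in D$. By (6), $u'=u-m$ and $u=u'-m$. This gives $2m=0$, which is false. The same argument applies to $Y$.

So all colour classes are singletons, and exactly six triples of $S$ avoid the index $0$. Each $X$-coloured index $i$ begins two of them, and these two differ in both other entries. By (6), exactly one of the two has $j=i-m$. Thus the translation-invariant condition $j=i-m$ splits the six triples into two sets of three. Every orbit has at least two members avoiding $0$, so each set of three comes from a single orbit. Then $S$ has only two orbits, a contradiction.

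Therefore each colouring has a class of size two. Applying (∗) to $Z$ and then to $X$ shows that the three colourings coincide. The triples of $S$ avoiding $0$ are thus the orderings of the two sets $\{u,u',l\}$ with $l\in D$.

A three-element subset of $\mathbb Z/5$ has exactly two translates avoiding $0$. So these two sets are translates of each other, and $S$ consists of all orderings of their translates. After changing $\sigma$, the two sets are $\{1,2,3\}$ and $\{2,3,4\}$. In particular, the indices $1$ and $4$ have the same colour.

**Step 5: the coefficients.** By (3), after extracting row and column factors, the part of $T$ with indices in $\{1,2,3\}$ is
$$\gamma\det\begin{pmatrix}x_1&ax_2&aa'x_3\\ y_1&by_2&bb'y_3\\ z_1&z_2&z_3\end{pmatrix}$$
with $\gamma,a,a',b,b'\in k^*$. Comparing coefficients gives
$$a=-\frac{T_{231}}{T_{132}},\quad b=-\frac{T_{321}}{T_{312}},\quad a'=-\frac{T_{312}}{T_{213}},\quad b'=-\frac{T_{132}}{T_{123}},\quad\gamma=\frac{T_{123}}b .$$
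So all five constants lie in $F$. Since $\pi_me_4$ is a nonzero multiple of $\pi_me_1$,
$$a^\sigma=-\frac{T_{342}}{T_{243}}=-\frac{T_{312}}{T_{213}}=a',\qquad b^\sigma=-\frac{T_{432}}{T_{423}}=-\frac{T_{132}}{T_{123}}=b'.$$
The six terms of this determinant represent the six orbits of $S$. Hence
$$T=\operatorname{Tr}\bigl(\gamma\,W_{a,b}(x^\sigma,y^\sigma,z^\sigma)\bigr),$$
and Lemma 2 completes the proof. ∎

### Proof of Theorem B

By Lemma 3 we may assume $T$ is normal. If it has at most two orbits, it is $K$-isotopic to a field or a twisted field. Otherwise Proposition 8 and Lemma 1 show that it is $K$-isotopic to $M(\sigma,a,b)$ with $N(a),N(b),1$ distinct.

By Section 4, the listed algebras represent each class exactly once. Their number is
$$1+6(q-2)+2(q-2)(q-3)=2q^2-4q+1.$$
An automorphism of $K$ with fixed field $\mathbb F_{p^d}$ fixes exactly those classes whose norm parameters lie in $\mathbb F_{p^d}$. There are $2p^{2d}-4p^d+1$ such classes and $\varphi(h/d)$ such automorphisms. Burnside's lemma gives the number of isotopy classes. ∎

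## 6. An application to rank-metric codes

**Corollary.** For $q\ge149$, the number of five-dimensional subspaces of $K^{5\times5}$ whose nonzero elements are all invertible is
$$\frac{|\mathrm{GL}_5(q)|^2}{5}\left(\frac1{(q^5-1)^2}+\frac{6(q-2)}{(q^5-1)(q-1)}+\frac{2(q-2)(q-3)}{(q-1)^2}\right).$$

*Proof.* A nonsingular form is such a subspace together with an ordered basis. So a class with stabiliser $G\le\mathrm{GL}_5(q)^3$ contributes $|\mathrm{GL}_5(q)|^2/|G|$ subspaces.

By Section 4, each element of $G$ is a common shift combined with a scaling $(g_1,g_2,g_3)$. All five shifts occur, because conjugation preserves norms. The field is fixed by $(q^5-1)^2$ scalings. For a twisted field the conditions are $g_1g_2g_3=1$ and $g_1^{q^i-1}g_2^{q^j-1}=1$, which have $(q^5-1)(q-1)$ solutions.

For $M(\sigma,a,b)$, formula (2) forces $g_1/g_3,\,g_2/g_3\in K$. Then $g_3^{1+\sigma+\sigma^2}\in K$, so $g_3^{\sigma^3}=g_3$ and $g_3\in K$. This leaves $(q-1)^2$ scalings. ∎

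These subspaces are the linear $5\times5$ MRD codes of minimum distance five. The formula for prime dimension in [GRSZ] counts only fields and twisted fields, so it omits the last term. That term dominates: the proportion of these codes that come from fields or twisted fields is $O(q^{-5})$.

## References

- [Al] A. A. Albert, Finite division algebras and finite planes, *Proc. Sympos. Appl. Math.* 10 (1960).
- [AP] Y. Aubry, M. Perret, A Weil theorem for singular curves, in *Arithmetic, Geometry and Coding Theory*, de Gruyter, 1996.
- [At] M. D. Atkinson, Primitive spaces of matrices of bounded rank II, *J. Austral. Math. Soc. Ser. A* 34 (1983).
- [BEL] S. Ball, G. Ebert, M. Lavrauw, A geometric construction of finite semifields, *J. Algebra* 311 (2007).
- [BJJ] M. Biliotti, V. Jha, N. L. Johnson, The collineation groups of generalized twisted field planes, *Geom. Dedicata* 76 (1999).
- [CM] A. Cafure, G. Matera, Improved explicit estimates on the number of solutions of equations over a finite field, *Finite Fields Appl.* 12 (2006).
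- [EH] D. Eisenbud, J. Harris, Vector spaces of matrices of low rank, *Adv. Math.* 70 (1988).
- [Gr] P. Grozman, Classification of bilinear invariant operators on tensor fields, *Funct. Anal. Appl.* 14 (1980).
- [GRSZ] A. Gruica, A. Ravagnani, J. Sheekey, F. Zullo, Rank-metric codes, semifields, and the average critical problem, arXiv:2201.07193.
- [Ka] I. Kaplansky, Three-dimensional division algebras II, *Houston J. Math.* 1 (1975).
- [Kn] D. E. Knuth, Finite semifields and projective planes, *J. Algebra* 2 (1965).
- [LS] M. Lavrauw, J. Sheekey, On BEL-configurations and finite semifields, arXiv preprint, February 2014.
- [M1] G. Menichetti, On a Kaplansky conjecture concerning three-dimensional division algebras over a finite field, *J. Algebra* 47 (1977).
- [M2] G. Menichetti, $n$-dimensional algebras over a field with a cyclic extension of degree $n$, *Geom. Dedicata* 63 (1996).
- [MP] G. Marino, O. Polverino, On isotopisms and strong isotopisms of commutative presemifields, *J. Algebraic Combin.* 36 (2012).
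- [NZ] G. P. Nagy, Y. Zhou, Semifields in prime dimensions and counterexamples to Kaplansky's conjecture, arXiv:2609.32651.
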